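\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title{Minimal-norm anti-aliasing sets and\\ the optimal Euclidean distortion of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We embed the flat torus $\R^d/L$ into Euclidean space by weighted characters. The frequencies are obtained by rounding Gaussian vectors to the dual lattice. The rounding uses an anti-aliasing set whose elements have minimal norm with respect to a random quadratic form. We prove that the distortion is $O(\sqrt d)$ for every lattice $L$. This matches the lower bound of Khot and Naor and removes the factor $\sqrt{\log d}$ from the upper bound of Agarwal, Regev and Tang. The embedding has two further properties: (i) in the distortion bound, $d$ can be replaced by the largest number of dimensions which $L$ has on one dyadic scale, and this is again sharp; (ii) $O(d\log d)$ characters are enough, so the dimension of the target space is optimal up to a logarithm.
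\end{abstract}

\section{Introduction}\label{sec:1}

How well a flat torus can be represented in Euclidean space is a basic question on metric embeddings, and it is closely related to the closest vector problem. Let $L\subset\R^d$ be a lattice of full rank. The distance between the classes of $x$ and $x'$ in $\R^d/L$ is $\|x-x'\|_L$, where
\[
 \|x\|_L:=\min_{v\in L}\|x+v\|_2 .
\]
A map $F$ from $\R^d/L$ into a normed space has \emph{distortion} at most $D$ if there is an $s>0$ such that
\begin{equation}\label{eq:dist}
 s\,\|x-x'\|_L\le\|F(x)-F(x')\|\le sD\,\|x-x'\|_L
 \qquad\text{for all }x,x'\in\R^d.
\end{equation}
The least distortion into a Hilbert space is denoted by $c_2(\R^d/L)$. It equals $\pi/2$ for $L=\Z^d$. The problem is to find how large it can be for a general lattice.

In \cite{KN}, Khot and Naor constructed lattices for which $c_2(\R^d/L)=\Omega(\sqrt d)$, proved the upper bound $O(d^{3d/2})$, and asked for the true growth. Haviv and Regev \cite{HR} reduced the upper bound to $O(d\sqrt{\log d})$. Agarwal, Regev and Tang \cite{ART} obtained $O(\sqrt{d\log d})$, which is the best bound that we are aware of, and left open whether the logarithm is needed. Both of these constructions superpose Gaussian embeddings on many scales along a filtration of the lattice, and their target space has infinite dimension. In \cite{HLVZ} the problem was written as a semidefinite program over weighted characters, and it was shown that an optimal embedding of finite dimension exists.

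The quotient norm $\|\cdot\|_L$ also appears in the numerical analysis of the Schr\"odinger equation. Suzuki, Suryanarayana and Nuyens \cite{SSN} represent each class of aliased frequencies of a lattice point set by an element of minimal norm. The resulting \emph{anti-aliasing set} has two useful properties. The Fourier transform on it is unitary, and the norms of its elements satisfy the triangle inequality modulo the lattice. In \cite{SSN} these properties give commutator bounds which are uniform in the discretization. Here we borrow the term and use the analogous properties of Voronoi cells to construct a probability distribution on the dual lattice, and we allow the norm which is minimized to be random. Unitarity shows that the distribution separates points of the torus, with no loss depending on the dimension. Minimality bounds its second moments, and hence the Lipschitz constant of the embedding.

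Several other ingredients come from earlier work. The second moments are bounded by an argument of Regev and Stephens-Davidowitz \cite{RS}, which builds on \cite{SW}, together with the solution of the slicing problem by Klartag and Lehec \cite{KL}, which builds on \cite{G}. Rounding after a uniform random shift is the dithered quantization of information theory, see \cite{ZF}. The passage from all quadratic forms to one distribution is a minimax step of the kind used in \cite{DGLN}. Rounding along a filtration is due to Babai \cite{B}. Estimating the distance to a lattice by sampled dual vectors with bounded second moments goes back to Aharonov and Regev \cite{AR}.

The main result is that $c_2(\R^d/L)=O(\sqrt d)$ for every lattice, so the worst distortion of a $d$-dimensional flat torus is $\Theta(\sqrt d)$. More precisely, we obtain distortion $O(\sqrt m)$ in dimension $O(d\log(4m))$, where $m\le d$ is the width of the lattice, see Definition~\ref{def:width}.

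Section~\ref{sec:2} contains the construction and the distortion bound. In Section~\ref{sec:3} we compare this bound with lower bounds and apply it to other norms and to Cayley graphs. In Section~\ref{sec:4} the distributions are replaced by finitely many frequencies. Section~\ref{sec:5} concludes the paper.

Throughout, $\e(t):=\exp(2\pi\mathrm{i}t)$, and $M\preceq M'$ means that $M'-M$ is positive semidefinite. For a random variable $X$ we write $\|X\|_{L_2}:=(\E|X|^2)^{1/2}$. The letters $c$, $C$ and $C_1$ denote positive absolute constants, and the value of $C$ may change from line to line.

\section{The method}\label{sec:2}

We first collect what we need about lattices. We then construct a rounding procedure for lattices which live on a single scale, and finally we combine the scales.

\subsection{Lattices}

A lattice is always regarded as having full rank in its linear span. Its \emph{dual} $L^*$ consists of the vectors $y$ in that span with $v\cdot y\in\Z$ for all $v\in L$.

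\begin{definition}[Filtration]
A filtration of $L$ is an ordered orthogonal decomposition $E_1\oplus\dots\oplus E_k$ of its span such that, for every $i$, the sublattice $L\cap(E_1\oplus\dots\oplus E_i)$ spans $E_1\oplus\dots\oplus E_i$. The $i$th factor is the orthogonal projection of this sublattice onto $E_i$.
\end{definition}

The same subspaces in reverse order form a filtration of $L^*$. Its factors are the duals of the factors of $L$.

\begin{definition}[Stable and balanced lattices]
A lattice is stable if its determinant is $1$ and every nonzero sublattice has determinant at least $1$. A lattice has scale $\delta>0$ if it is $\delta$ times a stable lattice. It is balanced if it has a filtration whose factors have scales in $[1/2,2]$.
\end{definition}

The following facts go back to Stuhler \cite{St} and Grayson \cite{Gr}.

\begin{lemma}[Canonical filtration]\label{lem:canonical}
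The following hold.
\\[2mm]
(\textit{i}) The dual of a stable lattice is stable, and the set of stable lattices in $\R^d$ is compact.
\\[2mm]
(\textit{ii}) Let $L\subset\R^d$ be stable. Then either $L$ has a filtration into two nonzero stable factors, or $TL$ is stable for all matrices $T$ of determinant $1$ in a neighbourhood of $I$.
\\[2mm]
(\textit{iii}) Every lattice has a unique filtration, called canonical, whose factors are nonzero and have scales $\delta_1<\dots<\delta_k$.
\end{lemma}
\begin{proof}
See \cite[Section~2]{RS}.
\end{proof}

Hence the dual of a balanced lattice is balanced. Moreover, every nonzero vector of a balanced lattice has length at least $1/2$, because its last nonzero component belongs to a factor.

\begin{definition}[Windows and width]\label{def:width}
For $j\in\Z$, the window $H_j$ is the sum of those subspaces of the canonical filtration of $L$ whose factors have scales in $[2^j,2^{j+1})$. We put $d_j:=\dim H_j$ and $J:=\{j:d_j>0\}$. The width of $L$ is $m:=\max_j d_j$.
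\end{definition}

The windows $H_j$, $j\in J$, in increasing order, form a filtration of $L$. We denote its factors by $\Gamma_j\subset H_j$, and note that $2^{-j}\Gamma_j$ is balanced. Let $P_j$ be the orthogonal projection onto $H_j$, and let $H_{\ge j}$ and $P_{>j}$ have the obvious meaning. By duality, $P_j$ maps $L^*\cap H_{\ge j}$ onto $\Gamma_j^*$. Since $\Gamma_j^*$ is a free abelian group, we can fix a homomorphism
\begin{equation}\label{eq:lift}
 \iota_j:\Gamma_j^*\to L^*\cap H_{\ge j}
 \qquad\text{with}\qquad P_j\,\iota_j(\eta)=\eta .
\end{equation}
From now on, the indices of windows range over $J$.

\subsection{Anti-aliasing sets with small second moments}

For a positive definite matrix $Y$ we define
\[
 \|x\|_{L,Y}:=\min_{v\in L}\bigl((x+v)^\top Y(x+v)\bigr)^{1/2}.
\]

\begin{definition}[Anti-aliasing set]
An anti-aliasing set for $L\subset\R^d$ is a measurable set which contains exactly one element of every class of $\R^d/L$. The set $\calA_Y(L)$ contains from each class the element with the smallest value of $x^\top Yx$, where ties are broken lexicographically.
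\end{definition}

Up to a null set, $\calA_Y(L)$ is the Voronoi cell of $L$ for the form $Y$, which is a symmetric convex body. If $L\subset\Z^d$, then the integer points of $\calA_I(L)$ form an anti-aliasing set of the kind used in \cite{SSN}. As in that paper, the sum of two minimal representatives represents the sum of their classes, so that
\begin{equation}\label{eq:triangle}
 \|x+x'\|_{L,Y}\le\|x\|_{L,Y}+\|x'\|_{L,Y}.
\end{equation}
We write $G_Y(L)$ for the mean of $\|x\|_{L,Y}^2$ over $\R^d/L$. This equals the mean of $x^\top Yx$ over $\calA_Y(L)$, and it is at most the mean of $x^\top Yx$ over any other anti-aliasing set.

\begin{theorem}[Slicing theorem]\label{thm:slicing}
There is an absolute constant $\kappa\ge1$ with the following property. If a convex body $K\subset\R^d$ has volume $1$, barycentre $0$ and $\int_Kxx^\top\rd x=\ell^2I$, then $\ell\le\kappa$.
\end{theorem}
\begin{proof}
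See \cite{KL}.
\end{proof}

The next lemma follows \cite[Section~6]{RS}. We include the proof because we need it for an arbitrary form $Y$.

\begin{lemma}[Second moments]\label{lem:moments}
Let $L\subset\R^d$ be a lattice and let $Y$ be positive definite. Then the following hold.
\\[2mm]
(\textit{i}) If $L$ is stable, then $G_Y(L)\le\kappa^2\tr Y$.
\\[2mm]
(\textit{ii}) If $L$ is balanced, then $G_Y(L)\le4\kappa^2\tr Y$, and $\|x\|_{L,Y}^2\le16\kappa^2\tr Y$ for all $x\in\R^d$.
\end{lemma}
\begin{proof}
Consider a filtration of $L$ with factors $L_i\subset E_i$, and let $Y_i$ be the restriction of the quadratic form $Y$ to $E_i$. The sum of the sets $\calA_{Y_i}(L_i)$ is an an anti-aliasing set for $L$. The components of a uniform point in it are independent and have mean zero. Therefore
\begin{equation}\label{eq:subadd}
 G_Y(L)\le\sum_iG_{Y_i}(L_i),
 \qquad\text{while}\qquad
 \sum_i\tr Y_i=\tr Y .
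\end{equation}
(\textit{i}) We use induction on $d$. The function $L\mapsto G_Y(L)$ is continuous, so by Lemma~\ref{lem:canonical} we may assume that $L$ maximizes it among the stable lattices. If $L$ has a filtration into two nonzero stable factors, then the claim follows from \eqref{eq:subadd} and the induction hypothesis.

Otherwise, which includes the case $d=1$, let $Z$ be any matrix with trace zero and put $T_t:=\exp(tZ)$. Then $T_tL$ is stable for small $|t|$. The set $\calA:=\calA_Y(L)$ has volume $1$, and
\[
 G_Y(T_tL)=\int_{\calA}\min_{v\in L}\,(x+v)^\top T_t^\top YT_t(x+v)\rd x .
\]
For $x$ in the interior of $\calA$, the minimum is attained at $v=0$ when $|t|$ is small. The forms $T_t^\top YT_t$ and $Y$ agree up to a factor $1+O(|t|)$, so the difference quotients of the integrand are uniformly bounded. By dominated convergence, the derivative at $t=0$ exists and equals $2\tr(MYZ)$, where $M:=\int_\calA xx^\top\rd x$. It vanishes by maximality. Since $Z$ was arbitrary, $MY=\lambda I$ for some $\lambda>0$.

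The symmetric body $(\det Y)^{-1/(2d)}\,Y^{1/2}\calA$ has volume $1$ and second moment matrix $\lambda(\det Y)^{-1/d}I$. Theorem~\ref{thm:slicing} and the inequality of arithmetic and geometric means now give
\[
 G_Y(L)=\tr(MY)=d\lambda\le\kappa^2d\,(\det Y)^{1/d}\le\kappa^2\tr Y .
\]
(\textit{ii}) The first bound follows from (\textit{i}) and \eqref{eq:subadd}, since the scales of the factors are at most $2$. For the second, let $u$ be uniform on $\R^d/L$. By \eqref{eq:triangle} we have $\|x\|_{L,Y}\le\|x+u\|_{L,Y}+\|u\|_{L,Y}$. Taking $L_2$ norms in $u$ gives $\|x\|_{L,Y}\le2\,G_Y(L)^{1/2}$.
\end{proof}

Lemma~\ref{lem:moments} bounds the second moments of $\calA_Y(L)$ only on average over directions. We need a bound in every direction, and we obtain it by making $Y$ random.

\begin{lemma}[Random anti-aliasing set]\label{lem:random}
Let $L\subset\R^d$ be balanced. There is a random positive definite matrix $Y$, taking finitely many values, such that a point $u$ drawn uniformly from $\calA_Y(L)$ satisfies
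\[
 \E\,uu^\top\preceq9\kappa^2I
 \qquad\text{and}\qquad
 \|u\|_2\le6\kappa\sqrt d .
\]
\end{lemma}
\begin{proof}
We consider the forms $Y=Y_0+I/d$ with $Y_0\succeq0$ and $\tr Y_0=1$. Let $M_Y$ be the mean of $xx^\top$ over $\calA_Y(L)$. Since $\tr Y=2$, Lemma~\ref{lem:moments} gives
\begin{equation}\label{eq:test}
 \tr(Y_0M_Y)\le G_Y(L)\le8\kappa^2 .
\end{equation}
It also gives $\|x\|_2^2\le d\,x^\top Yx\le32\kappa^2d$ for all $x\in\calA_Y(L)$, which is the second claim.

For the first claim it suffices to show that the convex hull of these matrices $M_Y$ meets the open convex set of symmetric matrices $M\prec9\kappa^2I$. Suppose that it does not. By separation there is a symmetric $Y_0\ne0$ with $\tr(Y_0M)\le\tr(Y_0M_Y)$ for all such $M$ and $Y$. The left-hand side is bounded above only if $Y_0\succeq0$, so we may normalize $\tr Y_0=1$. Letting $M$ tend to $9\kappa^2I$ and taking $Y=Y_0+I/d$ contradicts \eqref{eq:test}.
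\end{proof}

\subsection{Rounding to the dual lattice}

Let $\Gamma\subset\R^d$ be balanced. We draw $Y$ and $u$ as in Lemma~\ref{lem:random}, applied to the balanced lattice $\Gamma^*$. For $t\in\R^d$ we define the \emph{rounding} $R(t)$ as the unique element of $\Gamma^*$ with
\[
 t+u-R(t)\in\calA_Y(\Gamma^*).
\]
Each use of $R$ is made with a fresh pair $(Y,u)$. The following theorem is the key step.

\begin{theorem}[Rounding]\label{thm:rounding}
Let $\Gamma\subset\R^d$ be balanced. Then the following properties hold for all $x\in\R^d$.
\\[2mm]
(\textit{i}) (Rounding error) For every $t\in\R^d$,
\[
 \|x\cdot(t-R(t))\|_{L_2}\le6\kappa\|x\|_2
 \qquad\text{and}\qquad
 \|t-R(t)\|_2\le12\kappa\sqrt d .
\]
(\textit{ii}) (Aliasing) If $g$ is a centred Gaussian vector with covariance $\sigma^2I$, independent of $(Y,u)$, then
\[
 0\le\E\,\e(x\cdot R(g))\le\exp\bigl(-2\pi^2\sigma^2\|x\|_\Gamma^2\bigr).
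\]
\end{theorem}
\begin{proof}
We condition on $Y$ and write $r(w)$ for the representative of $w\in\R^d$ in $\calA_Y(\Gamma^*)$. Then $u=r(u)$ and
\begin{equation}\label{eq:R}
 R(t)=t+r(u)-r(u+t).
\end{equation}
(\textit{i}) Both $r(u)$ and $r(u+t)$ are uniform on $\calA_Y(\Gamma^*)$. The claims follow from Lemma~\ref{lem:random} and the triangle inequality.
\\[2mm]
(\textit{ii}) The function $\phi(w):=\e(x\cdot r(w))$ is $\Gamma^*$-periodic and has modulus $1$. The characters $\e(v\cdot w)$, $v\in\Gamma$, form an orthonormal basis on the anti-aliasing set. Hence the Fourier coefficients $c_v$ of $\phi$ satisfy $\sum_{v\in\Gamma}|c_v|^2=1$. By \eqref{eq:R} and Parseval's identity,
\[
 \E_u\,\e(x\cdot R(g))
 =\e(x\cdot g)\,\E_u\,\phi(u)\overline{\phi(u+g)}
 =\sum_{v\in\Gamma}|c_v|^2\,\e((x-v)\cdot g).
\]
Taking the expectation over $g$ gives
\[
 \sum_{v\in\Gamma}|c_v|^2\exp\bigl(-2\pi^2\sigma^2\|x-v\|_2^2\bigr).
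\]
This is a convex combination of numbers in $[0,\exp(-2\pi^2\sigma^2\|x\|_\Gamma^2)]$. Averaging over $Y$ completes the proof.
\end{proof}

For a discrete Gaussian on $\Gamma^*$, Poisson summation gives a sum over all aliases $x-v$, and one has to control how many of them are short. In Theorem~\ref{thm:rounding} the weights of the aliases add up to one, so their number plays no role.

\subsection{Combining the scales}

We return to a general lattice $L$. Given random vectors $y_j\in L^*\cap H_{\ge j}$, $j\in J$, we define
\begin{equation}\label{eq:F}
 F(x):=\bigl(2^j\,\e(x\cdot y_j)\bigr)_{j\in J},
\end{equation}
with values in the orthogonal sum of the corresponding $L_2$ spaces. The map $F$ is $L$-periodic, and $\|F(x)-F(x')\|=\Psi(x-x')$, where
\[
 \Psi(x):=\Bigl(\sum_j\psi_j(x)^2\Bigr)^{1/2},
 \qquad
 \psi_j(x):=2^j\,\|1-\e(x\cdot y_j)\|_{L_2}.
\]
The next lemma is stated for general distributions, because we will use it again in Section~\ref{sec:4}.

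\begin{lemma}[Combining the windows]\label{lem:combine}
Let $A,B,c_0>0$ and $\sigma:=(2\pi A+1)/c_0$. Suppose that for every $i\in J$ and every $x\in H_i$ we have
\begin{align}
 \psi_i(x)&\ge c_0\min\bigl(2^i,\sigma\|x\|_{\Gamma_i}\bigr),\label{eq:a}\\
 \|x\cdot y_i\|_{L_2}&\le B\,2^{-i}\|x\|_2,\label{eq:b}\\
 \sum_{j<i}2^{j-i}\,\E(x\cdot y_j)^2&\le A^2\,4^{-i}\|x\|_2^2.\label{eq:c}
\end{align}
Then, for all $x\in\R^d$,
\[
 \bigl(1+22\kappa^2\sigma^2m\bigr)^{-1/2}\,\|x\|_L\le\Psi(x)\le2\pi(A+B)\,\|x\|_L .
\]
\end{lemma}
\begin{proof}
We first bound the influence of the higher windows. Put $\varepsilon_j(x):=2^j\|(P_{>j}x)\cdot y_j\|_{L_2}$. Since $y_j\in H_{\ge j}$, we have $x\cdot y_j=(P_jx)\cdot y_j+(P_{>j}x)\cdot y_j$. Together with $|\e(s)-\e(t)|\le2\pi|s-t|$, this gives
\begin{equation}\label{eq:perturb}
 |\psi_j(x)-\psi_j(P_jx)|\le2\pi\varepsilon_j(x).
\end{equation}
The Cauchy--Schwarz inequality and $\sum_{i>j}2^{j-i}\le1$ show that
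\[
 \varepsilon_j(x)^2\le\sum_{i>j}2^{i+j}\,\E\bigl((P_ix)\cdot y_j\bigr)^2.
\]
Summing over $j$ and using \eqref{eq:c} for each $i$, we obtain
\begin{equation}\label{eq:eps}
 \sum_j\varepsilon_j(x)^2\le A^2\|x\|_2^2
 \qquad\text{for all }x\in\R^d.
\end{equation}

For the upper bound, \eqref{eq:b} and \eqref{eq:perturb} give $\psi_j(x)\le2\pi B\|P_jx\|_2+2\pi\varepsilon_j(x)$. Hence $\Psi(x)\le2\pi(A+B)\|x\|_2$ by \eqref{eq:eps}. As $\Psi$ is $L$-periodic, we may replace $x$ by a representative of minimal norm.

For the lower bound we choose a different representative. We go through the windows in decreasing order. In window $j$ we subtract a vector of $L\cap H_{\le j}$ which makes $P_jx$ a representative of minimal norm modulo $\Gamma_j$. This does not change the higher components. We may thus assume that
\begin{equation}\label{eq:aj}
 a_j:=\|P_jx\|_2=\|P_jx\|_{\Gamma_j}\le4\kappa\,2^j\sqrt m
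 \qquad\text{for all }j\in J,
\end{equation}
where the inequality is Lemma~\ref{lem:moments}(\textit{ii}) with $Y=I$. By \eqref{eq:a} and \eqref{eq:perturb},
\begin{equation}\label{eq:window}
 c_0\min(2^j,\sigma a_j)\le\psi_j(x)+2\pi\varepsilon_j(x).
\end{equation}

Let $k$ be the largest index with $\sigma a_k>2^k$, and let $k=-\infty$ if there is none. Put $X:=\|P_{>k}x\|_2$. For $j\ge k$ we have $\varepsilon_j(x)=\varepsilon_j(P_{>k}x)$, so \eqref{eq:eps} gives $\sum_{j\ge k}\varepsilon_j(x)^2\le A^2X^2$. Taking the $\ell_2$ norm of \eqref{eq:window} over $j>k$ yields $c_0\sigma X\le\Psi(x)+2\pi AX$. By the choice of $\sigma$, this means that
\[
 X\le\Psi(x).
\]
If $k=-\infty$, then $X=\|x\|_2\ge\|x\|_L$ and we are done. Otherwise \eqref{eq:window} for $j=k$ gives
\[
 c_02^k\le\Psi(x)+2\pi AX\le c_0\sigma\,\Psi(x).
\]
Using \eqref{eq:aj} for the windows $j\le k$, we conclude that
\[
 \|x\|_L^2\le X^2+\sum_{j\le k}a_j^2
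 \le X^2+\tfrac{64}{3}\kappa^2m\,4^k
 \le\bigl(1+22\kappa^2\sigma^2m\bigr)\Psi(x)^2 .
\]
This proves the lemma.
\end{proof}

Let $R$ be the rounding for the balanced lattice $2^{-j}\Gamma_j$. Then $R_j(t):=2^{-j}R(2^jt)$ rounds points of $H_j$ to $\Gamma_j^*$. Algorithm~\ref{alg:freq} shows how the frequency $y_j$ is drawn. It produces a vector of $\Gamma_j^*$, lifts it to $L^*$ by \eqref{eq:lift}, and then reduces the higher components one after the other.

\begin{algorithm}
\caption{The frequency for window $j$}\label{alg:freq}
\begin{algorithmic}
\State Input: the windows of $L$, an index $j\in J$, and $\sigma>0$
\State Draw a centred Gaussian vector $g\in H_j$ with covariance $\sigma^2I$
\State $y\gets\iota_j(R_j(2^{-j}g))$
\For{$i\in J$ with $i>j$, in increasing order}
 \State $y\gets y-\iota_i(R_i(P_iy))$ \Comment{The components below $i$ do not change}
\EndFor
\State Output: $y_j:=y\in L^*\cap H_{\ge j}$
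\end{algorithmic}
\end{algorithm}

\subsection{Total distortion bound}

Theorem~\ref{thm:rounding} supplies all three hypotheses of Lemma~\ref{lem:combine}.

\begin{theorem}[Total distortion bound]\label{thm:main}
There is an absolute constant $C$ such that every lattice $L\subset\R^d$ of width $m$ satisfies
\[
 c_2(\R^d/L)\le C\sqrt m\le C\sqrt d .
\]
\end{theorem}
\begin{proof}
We take $A:=6\kappa$, $c_0:=1$, $\sigma:=2\pi A+1$ and $B:=\sigma+6\kappa$, and we draw the vectors $y_j$ by Algorithm~\ref{alg:freq}. Let $i\in J$ and $x\in H_i$.

We have $x\cdot y_i=(2^{-i}x)\cdot R(g)$, where $R$ is the rounding for $2^{-i}\Gamma_i$. Put $s:=\sigma2^{-i}\|x\|_{\Gamma_i}$. By Theorem~\ref{thm:rounding}(\textit{ii}),
\[
 \E|1-\e(x\cdot y_i)|^2\ge2\bigl(1-\exp(-2\pi^2s^2)\bigr)\ge\min(1,s^2),
\]
which is \eqref{eq:a}. Writing $R(g)=g-(g-R(g))$ and applying Theorem~\ref{thm:rounding}(\textit{i}) conditionally on $g$ gives \eqref{eq:b}.

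For $j<i$, the component $P_iy_j$ equals $t-R_i(t)$, where $t$ is determined by the earlier steps of the algorithm. Conditioning on these steps, Theorem~\ref{thm:rounding}(\textit{i}) gives $\E(x\cdot y_j)^2\le A^24^{-i}\|x\|_2^2$. Since $\sum_{j<i}2^{j-i}\le1$, we obtain \eqref{eq:c}.

By Lemma~\ref{lem:combine}, the map \eqref{eq:F} has distortion at most $2\pi(A+B)(1+22\kappa^2\sigma^2m)^{1/2}$. All constants here are absolute.
\end{proof}

In particular, the distortion is bounded independently of $d$ whenever every window has bounded dimension. The spread of the scales does not enter the bound.

\section{Sharpness and applications}\label{sec:3}

We now show that Theorem~\ref{thm:main} cannot be improved in terms of $d$ and $m$. The lower bound is that of Khot and Naor \cite{KN}: there is a $c>0$ such that, for every $m$, some lattice $L'\subset\R^m$ has the property that every embedding of $\R^m/L'$ into $L_1$ has distortion at least $c\sqrt m$.

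\begin{theorem}[Optimal distortion]\label{thm:sharp}
Let $1\le m\le d$ and $1\le p\le2$. Over all lattices $L\subset\R^d$ of width at most $m$, the supremum of the least distortion of $\R^d/L$ into $L_p$ lies between $c\sqrt m$ and $C\sqrt m$. In particular,
\[
 c\sqrt d\le\sup_{L\subset\R^d}c_2(\R^d/L)\le C\sqrt d .
\]
\end{theorem}
\begin{proof}
A separable Hilbert space embeds isometrically into $L_p$, and $L_p$ embeds isometrically into $L_1$. The upper bound therefore follows from Theorem~\ref{thm:main}.

For the lower bound we take $L:=L'\oplus\tau\Z\oplus\tau^2\Z\oplus\dots\oplus\tau^{d-m}\Z$, where $\tau\ge2$ exceeds twice the largest scale of $L'$. By Lemma~\ref{lem:canonical}(\textit{iii}), the canonical filtration of $L$ consists of that of $L'$ followed by the added axes. Each added axis has a window of its own, so $L$ has width at most $m$. Finally, $\R^d/L$ contains an isometric copy of $\R^m/L'$.
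\end{proof}

The Euclidean case also determines the worst case over all norms.

\begin{corollary}[Other norms and Cayley graphs]\label{cor:cayley}
The following spaces embed into a Hilbert space with distortion at most $Cd$.
\\[2mm]
(\textit{i}) The quotient of any $d$-dimensional normed space by a lattice.
\\[2mm]
(\textit{ii}) Any finite abelian group with the word metric of $d$ generators.
\end{corollary}
\begin{proof}
(\textit{i}) By John's theorem, the norm is within a factor $\sqrt d$ of a Euclidean norm. The same then holds for the quotient metrics, and Theorem~\ref{thm:main} applies.
\\[2mm]
(\textit{ii}) The group is $\Z^d/L$, where $L$ is the lattice of relations. The word length of the class of $h$ is $\min_{v\in L}\|h+v\|_1$, so this is a subspace of a quotient as in (\textit{i}).
\end{proof}

The order $d$ is optimal in both parts, because quotients of the Hamming cube $\Z_2^d$ by suitable linear codes require distortion $\Omega(d)$, see \cite{KN}.

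\section{The distortion of the full discretization}\label{sec:4}

The map in Theorem~\ref{thm:main} may use infinitely many characters. We now replace each $y_j$ by the uniform distribution on a short list of dual vectors. Sampling each window separately against the whole torus would cost at least $d$ vectors per window. Lemma~\ref{lem:combine} avoids this, since its hypotheses only involve test vectors from one window at a time.

We use the matrix Chernoff inequality \cite[Theorem~1.1]{T} in the following form. Let $X_l$ be finitely many independent positive semidefinite $d\times d$ matrices with $X_l\preceq\beta I$ and $\sum_l\E X_l\preceq\mu I$. Then, for $\theta\ge2\exp(1)\mu$, the largest eigenvalue of $\sum_lX_l$ exceeds $\theta$ with probability at most $d\,2^{-\theta/\beta}$.

\begin{lemma}[Empirical rounding errors]\label{lem:empirical}
Let $\Gamma\subset\R^d$ be balanced. Let $t_l\in\R^d$ be finitely many points, with weights $\omega_l\ge0$ such that $\sum_l\omega_l\le1$ and $\omega_l\le1/(d\log_2(4d))$. If the points are rounded independently, then with probability at least $3/4$ we have
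\[
 \sum_l\omega_l\bigl(x\cdot(t_l-R(t_l))\bigr)^2\le(14\kappa)^2\|x\|_2^2
 \qquad\text{for all }x\in\R^d .
\]
\end{lemma}
\begin{proof}
Put $X_l:=\omega_l(t_l-R(t_l))(t_l-R(t_l))^\top$. By Theorem~\ref{thm:rounding}(\textit{i}) we can take $\mu=36\kappa^2$ and $\beta=144\kappa^2/\log_2(4d)$. The value $\theta=196\kappa^2$ is admissible, and $d\,2^{-\theta/\beta}\le1/4$.
\end{proof}

For the rest of this section we fix the absolute constants
\[
 A:=14\kappa,\qquad c_0:=\tfrac14,\qquad\sigma:=(2\pi A+1)/c_0,\qquad B:=8\sigma+14\kappa .
\]

\begin{lemma}[Finitely many frequencies for one window]\label{lem:finite}
There is an absolute constant $C_1\ge1$ with the following property. Let $\Gamma\subset\R^d$ be balanced and let $n\ge C_1d\log_2(4d)$ be an integer. Then there are $\eta_1,\dots,\eta_n\in\Gamma^*$ such that, for all $x\in\R^d$,
\begin{align}
 \frac1n\sum_{l=1}^n(x\cdot\eta_l)^2&\le B^2\|x\|_2^2,\label{eq:fin-upper}\\
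 \varphi(x):=\Bigl(\frac1n\sum_{l=1}^n|1-\e(x\cdot\eta_l)|^2\Bigr)^{1/2}&\ge c_0\min(1,\sigma\|x\|_\Gamma).\label{eq:fin-lower}
\end{align}
\end{lemma}
\begin{proof}
We take $\eta_l:=R(g_l)$, where the $g_l$ are independent centred Gaussian vectors with covariance $\sigma^2I$. The matrix with rows $g_l$ has expected operator norm at most $\sigma(\sqrt n+\sqrt d)\le2\sigma\sqrt n$, see \cite[Section~7.3]{V}. By Markov's inequality its norm is at most $8\sigma\sqrt n$ with probability at least $3/4$. We apply Lemma~\ref{lem:empirical} conditionally on the $g_l$, with weights $1/n$, and find that \eqref{eq:fin-upper} holds with probability at least $1/2$.

Next we consider the set $S:=\{x\in\R^d/\Gamma:\|x\|_\Gamma\ge1/\sigma\}$. Let $\mathcal N$ be a maximal subset of $S$ whose points have mutual distances at least $\rho:=1/(4\pi B)$. By Lemma~\ref{lem:moments}(\textit{ii}), their minimal representatives lie in a ball of radius $4\kappa\sqrt d$. Comparing volumes gives
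\[
 |\mathcal N|\le\bigl(1+8\kappa\sqrt d/\rho\bigr)^d .
\]
For fixed $x\in S$, the variables $|1-\e(x\cdot\eta_l)|^2$ are independent and lie in $[0,4]$. Their mean is at least $2(1-\exp(-2\pi^2))>1.9$ by Theorem~\ref{thm:rounding}(\textit{ii}). Hoeffding's inequality shows that $\varphi(x)<1$ has probability at most $\exp(-n/10)$. If $C_1$ is large enough, then $\varphi\ge1$ on all of $\mathcal N$ with probability at least $3/4$. We fix an outcome for which this and \eqref{eq:fin-upper} both hold.

The function $\varphi$ is even, subadditive and $\Gamma$-periodic, and \eqref{eq:fin-upper} implies $\varphi(x)\le2\pi B\|x\|_\Gamma$. Every point of $S$ is within distance $\rho$ of $\mathcal N$. Hence $\varphi\ge1-2\pi B\rho=1/2$ on $S$, which proves \eqref{eq:fin-lower} there.

It remains to treat $x$ with $0<\|x\|_2=\|x\|_\Gamma<1/\sigma$. Put $q:=\lceil1/(\sigma\|x\|_2)\rceil$, so that $1/\sigma\le\|qx\|_2\le2/\sigma\le1/4$. Nonzero vectors of $\Gamma$ have length at least $1/2$, and therefore $\|qx\|_\Gamma=\|qx\|_2$. Thus $qx\in S$ and
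\[
 \varphi(x)\ge\frac{\varphi(qx)}q\ge\frac1{2q}\ge\frac{\sigma\|x\|_2}4 .
\]
This proves \eqref{eq:fin-lower} in all cases.
\end{proof}

\begin{theorem}[Total distortion in finite dimension]\label{thm:finite}
Let $L\subset\R^d$ be a lattice of width $m$. There are $N\le Cd\log_2(4m)$ vectors $z_1,\dots,z_N\in L^*$ and weights $w_1,\dots,w_N>0$ such that
\begin{equation}\label{eq:final}
 \frac{\|x\|_L^2}{Cm}\le\sum_{\nu=1}^Nw_\nu\,|1-\e(x\cdot z_\nu)|^2\le\|x\|_L^2
 \qquad\text{for all }x\in\R^d.
\end{equation}
Hence $x\mapsto(\sqrt{w_\nu}\,\e(x\cdot z_\nu))_{\nu=1}^N$ embeds $\R^d/L$ into $\C^N$ with distortion $O(\sqrt m)$.
\end{theorem}
\begin{proof}
For $j\in J$ we put
\[
 n_j:=\Bigl\lceil C_1\log_2(4m)\sum_{i\ge j}2^{j-i}d_i\Bigr\rceil .
\]
Since $\sum_j\sum_{i\ge j}2^{j-i}d_i\le2d$ and $|J|\le d$, we have $N:=\sum_jn_j\le(2C_1+1)\,d\log_2(4m)$.

We apply Lemma~\ref{lem:finite} to $2^{-j}\Gamma_j$ with $n=n_j$. This gives vectors $\eta_{j,l}\in2^j\Gamma_j^*$, and we start from $y_{j,l}:=\iota_j(2^{-j}\eta_{j,l})$ for $l=1,\dots,n_j$.

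We then go through $i\in J$ in increasing order. We apply Lemma~\ref{lem:empirical} to the lattice $2^{-i}\Gamma_i$ and to the points $2^iP_iy_{j,l}$ with $j<i$, using the weights $2^{j-i}/n_j$. These weights sum to at most $1$. By the definition of $n_j$, each of them is at most $1/(d_i\log_2(4d_i))$. We fix an outcome for which the conclusion of that lemma holds, and we replace each of these $y_{j,l}$ by $y_{j,l}-\iota_i(R_i(P_iy_{j,l}))$. Afterwards
\begin{equation}\label{eq:fin-c}
 \sum_{j<i}\frac{2^{j-i}}{n_j}\sum_{l=1}^{n_j}(x\cdot y_{j,l})^2\le A^2\,4^{-i}\|x\|_2^2
 \qquad\text{for all }x\in H_i.
\end{equation}
The replacement does not change any component below $i$. Hence \eqref{eq:fin-c} is preserved by the later steps, and $P_jy_{j,l}=2^{-j}\eta_{j,l}$ throughout.

Let $y_j$ be uniformly distributed on the final list $y_{j,1},\dots,y_{j,n_j}$. Then \eqref{eq:fin-lower}, \eqref{eq:fin-upper} and \eqref{eq:fin-c} give \eqref{eq:a}, \eqref{eq:b} and \eqref{eq:c}, respectively. Lemma~\ref{lem:combine} now yields \eqref{eq:final}, with the vectors $y_{j,l}$ and the weights $4^j/(n_j(2\pi(A+B))^2)$.
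\end{proof}

A $d$-dimensional torus has no continuous injection into a space of real dimension less than $d$. The dimension in Theorem~\ref{thm:finite} is therefore optimal up to the factor $\log_2(4m)$.

The theorem also has a consequence in the setting of \cite{SSN}. Let $\Lambda\subset\R^d/\Z^d$ be a lattice point set of any rank, and let $\Lambda^\perp\subset\Z^d$ be its dual lattice. The pseudo-spectral negative Laplacian $D$ of that paper acts on functions on $\Lambda$. It multiplies the character $p\mapsto\e(h\cdot p)$ by $4\pi^2\|h\|_{\Lambda^\perp}^2$.

\begin{corollary}[Sparse stencils on lattice point sets]\label{cor:stencil}
For every lattice point set $\Lambda$ there are $N\le Cd\log_2(4d)$ points $z_\nu\in\Lambda$ and weights $w_\nu>0$ such that the difference operator
\[
 (Kf)(p):=4\pi^2\sum_{\nu=1}^Nw_\nu\bigl(2f(p)-f(p+z_\nu)-f(p-z_\nu)\bigr)
\]
satisfies $D/(Cd)\preceq K\preceq D$.
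\end{corollary}
\begin{proof}
We apply Theorem~\ref{thm:finite} to $L=\Lambda^\perp$, for which $L^*/\Z^d=\Lambda$. Both operators are diagonal in the orthogonal basis of characters. The eigenvalue of $K$ belonging to $h$ is $4\pi^2\sum_\nu w_\nu|1-\e(h\cdot z_\nu)|^2$, so the claim is \eqref{eq:final}.
\end{proof}

The size of the stencil and the ratio of the two bounds depend neither on the number of points nor on the generating vectors.

\section{Conclusion}\label{sec:5}

We embedded flat tori into Euclidean space by rounding Gaussian vectors to the dual lattice with minimal-norm anti-aliasing sets. The distortion is $O(\sqrt d)$, which together with \cite{KN} determines the worst case up to a constant factor. The bound improves to the square root of the width of the lattice, and it is attained with $O(d\log d)$ characters.

The method has some limitations. The constant depends on the slicing constant, and we have not tried to make it small. The embedding is fast to evaluate once its frequencies are known, but we do not have an efficient way to find them, since we use the canonical filtration and closest vectors. Also, our bound is sharp for the worst lattice of a given width, and not for each individual lattice. For example, $\Z^d$ has width $d$ but constant distortion.

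Two questions seem natural. One is whether the logarithm in the target dimension can be removed while keeping the distortion $O(\sqrt d)$. The other is the optimal dependence on $p$ for embeddings into $L_p$ with large $p$, where higher moments of the rounding error are likely to matter.

\end{document}
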